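\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Geodesic flows need one and a half derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a pseudo-Riemannian metric of class $\cC^{1,\alpha}$ with $\alpha>\frac12$, and more generally a Lipschitz metric of class $H^s$ with $s>\frac32$, has a unique measure preserving geodesic flow. The flow is defined almost everywhere and is stable under smoothing of the metric. No assumption on the curvature is made. The exponent is sharp: we construct a metric which is $\cC^{1,\alpha}$ for all $\alpha<\frac12$ and has no such flow. For $\alpha$ close to $1$, almost every geodesic is unique in the classical sense and, if timelike, locally maximal.
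\end{abstract}

\maketitle

\section{Introduction}

In a spacetime of class $\cC^{1,1}$ a freely falling particle is determined by its initial velocity, and it locally maximizes proper time. Hartman and Wintner showed that uniqueness and local extremality of geodesics can fail for $\cC^{1,\alpha}$-metrics, for every $\alpha<1$, see \cite{Har,HW,SS}. Nevertheless, much of Lorentzian geometry has been carried below this threshold. There are singularity theorems for $\cC^1$-metrics \cite{Graf,KOSS}, and Hawking's theorem and comparison theory are available for Lipschitz metrics \cite{CGHKS,BS}. Lange, Lytchak and S\"amann \cite{LLS} proved that maximal causal curves of a Lipschitz metric solve the geodesic equation in the sense of Filippov. In the same paper they raised the problem of understanding the geodesic \emph{flow} of Lorentzian and Riemannian metrics of low regularity.

The classical examples concern exceptional geodesics. They leave open whether free fall is deterministic for almost all initial velocities. The theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{Amb} provides a unique almost everywhere defined flow if the Christoffel symbols have bounded variation, so it still asks for two derivatives of the metric. On Alexandrov spaces the problem has been studied with the help of the curvature bound \cite{KLP}. Neither approach applies to a general $\cC^{1,\alpha}$-metric, whose curvature is not a measure.

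The earlier result closest to ours is due to Champagnat and Jabin \cite{CJ}, see also \cite{JM}. They discovered that a second order equation needs less than one derivative of its coefficients: Newton's equation $x''=F(x)$ has a unique flow if $F\in L^\infty\cap H^{3/4}$. The exponent $\frac12$ appears in their work as a lower limit for their quantitative estimates.

In this article we determine the critical exponent for the geodesic flow. It is half a derivative of the Christoffel symbols.

\subsection{Statement of results}
Let $g$ be a locally Lipschitz pseudo-Riemannian metric on an $n$-manifold $M$, $n\geq2$, and let $\m$ be the Liouville measure on $TM$. We use the notion of flow from \cite{DL,Amb}. A \emph{regular family} is a finite Borel measure $\eta$ on $\cC^1([0,T],M)$, concentrated on geodesics, whose image under $\gamma\mapsto\gamma'(t)$ is at most $C\m$, with $C$ independent of $t$. Let $V\subset TM$ be a relatively compact Borel set. A \emph{regular geodesic flow} on $V\times[0,T]$ is a Borel map $v\mapsto\gamma_v$ with $\gamma_v'(0)=v$ which sends $\m|_V$ to a regular family. We write $\Phi_t(v)=\gamma_v'(t)$.

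\begin{thm}\label{thm:main}
Let $g$ be locally Lipschitz and of class $H^s_{\rm loc}$ for some $s>\frac32$. For instance, let $g$ be $\cC^{1,\alpha}$ with $\alpha>\frac12$. Let $V$ be as above.
\begin{enumerate}
\item Every regular family is concentrated on a set of geodesics with pairwise different initial velocities. Up to null sets there is at most one regular geodesic flow on $V\times[0,T]$, and there is one if $T$ is small.
\item Let $g_k$ be smooth, locally uniformly Lipschitz metrics converging to $g$ in $W^{1,1}_{\rm loc}$. Assume that their geodesic flows keep $V$ in a fixed compact set up to time $T$, as is always the case for small $T$. Then these flows converge in measure on $V$, uniformly in time, to a regular geodesic flow $\Phi$ of $g$.
\item For each $t$, this map $\Phi_t$ is injective and preserves $\m$ on a subset of full measure. Up to a null set, $V$ is a countable union of sets on which all $\Phi_t$ are Lipschitz.
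\end{enumerate}
\end{thm}

In particular, on a closed Riemannian manifold of this regularity the flow exists for all times. The exponents $\frac32$ and $\frac12$ cannot be lowered:

\begin{thm}\label{thm:example}
There is a Riemannian metric on $\R^2$, of class $\cC^{1,\alpha}$ for every $\alpha<\frac12$ and Euclidean outside a compact set, and a non-empty bounded open set $V\subset T\R^2$ with the following properties.
\begin{enumerate}
\item Almost every $v\in V$ is the initial velocity of uncountably many geodesics $[0,1]\to\R^2$.
\item There is no regular geodesic flow on $V\times[0,T]$, for any $T>0$.
\end{enumerate}
\end{thm}

Products with flat factors give Riemannian metrics with properties (1) and (2) in all dimensions $n\geq2$. They also give Lorentzian ones, with $V$ consisting of timelike vectors, in all dimensions $n\geq3$.

Theorem \ref{thm:main} does not exclude that an exceptional geodesic branches off a flow line. For $\alpha$ close to $1$ this does not happen, and both phenomena found by Hartman and Wintner are confined to a null set.

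\begin{thm}\label{thm:classical}
Let $g$ be of class $\cC^{1,\alpha}$ with $\alpha>\frac{4n-1}{4n+1}$. Then almost every $v\in TM$ is the initial velocity of exactly one inextendible geodesic. If $g$ is Lorentzian, then for almost every timelike $v$ this geodesic is locally maximal.
\end{thm}

\subsection{Additional comments}
The estimates behind Theorem \ref{thm:main} use only that the acceleration is polynomial in the velocity, with coefficients in $L^\infty\cap H^\sigma$ for some $\sigma>\frac12$. Thus the same proof applies to $x''=F(x)$ and lowers the exponent $\frac34$ of \cite{CJ} to any $\sigma>\frac12$.

Theorem \ref{thm:main} complements Ambrosio's theorem and does not contain it, since a jump across a hypersurface just fails to be in $H^{1/2}$. For Sobolev vector fields, the Lipschitz property in (3) is known from \cite{CDL}, and almost everywhere uniqueness of trajectories, for integrability above the dimension, from \cite{CC}.

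We do not decide the endpoint case $\alpha=\frac12$, and we do not expect the exponent in Theorem \ref{thm:classical} to be optimal. Lightlike vectors form a null set, so our results say nothing about them.

The source of the number $\frac12$ is that integration along straight lines gains half a derivative in $L^2$. This is the dual form of the velocity averaging lemma \cite{GLPS}, and the idea of using such a gain for flows comes from \cite{CJ}. At wavelength $1/\lambda$, however, a geodesic looks straight only for a time $\lambda^{-1/2}$, which leaves a quarter of a derivative. We compare instead with the geodesics of a connection truncated slightly below frequency $\lambda$. Truncation of coefficients is a familiar device for wave equations, see e.g.\ \cite{Smith}. The new point is that the truncated flow averages as well as straight lines do wherever it is Lipschitz, and that averaging on one time scale yields the Lipschitz property on a longer one.

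The example is a cascade of scales accumulating at a hypersurface, as in the constructions of Aizenman \cite{Aiz} and Depauw \cite{Dep} for divergence free vector fields. Its mechanism is known in turbulence as spontaneous stochasticity \cite{BGK}. To realize it by a metric we use Luneburg's lenses \cite{Lun}.

\subsection{Structure of the text}
Section \ref{sec:not} fixes the notation. In Section \ref{sec:tame} we study the truncated flow near a curve along which the derivative of the connection has bounded integrals. Section \ref{sec:av} contains the averaging estimate and Section \ref{sec:stable} the induction over time scales. Theorem \ref{thm:main} is deduced in Section \ref{sec:flow} and Theorem \ref{thm:classical} in Section \ref{sec:classical}. The last two sections are independent of the others and prove Theorem \ref{thm:example}.

\section{Notation and conventions}\label{sec:not}

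By $|\cdot|$ we denote the Euclidean norm. In a chart, $\m=|\det g|\,dx\,dv$, and a \emph{geodesic} is a $\cC^{1,1}$-curve which satisfies
\[
\gamma''+\Gamma(\gamma)(\gamma',\gamma')=0
\]
at almost every time. Here $\Gamma$ is a locally bounded Borel representative of the Christoffel symbols, the continuous one if $g$ is $\cC^1$. By Fubini's theorem, almost every curve of a regular family spends no time in a given null set. So the choice of the representative is immaterial for regular families.

In Sections \ref{sec:tame}--\ref{sec:stable} we work in one chart. Multiplication by Lipschitz functions preserves $H^\sigma_{\rm loc}$ for $0\leq\sigma\leq1$. After cutting off, we may therefore assume that $\Gamma$ has compact support in $\R^n$ and
\[
\Gamma\in L^\infty\cap H^\sigma,\qquad \sigma=\tfrac12+3\kappa<1,\qquad\kappa>0 .
\]
A curve is \emph{$R$-bounded} if $|\gamma|,|\gamma'|,|\gamma''|\leq R$. Constants $C$ may depend on $n,\Gamma,R,T$, on the fixed exponents and on the regular family under consideration.

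The letters $\lambda,\mu,\nu$ stand for numbers in $\{1,2,4,\dots\}$. Let $\Gamma^\mu$ be the smooth Littlewood--Paley truncation of $\Gamma$ to frequencies $|\xi|\leq2\mu$. Set $\Gamma_1=\Gamma^1$ and $\Gamma_\lambda=\Gamma^\lambda-\Gamma^{\lambda/2}$ for $\lambda\geq2$, so that the latter has spectrum in $\{\lambda/2\leq|\xi|\leq2\lambda\}$. These functions extend holomorphically to $\C^n$, and
\begin{equation}\label{eq:LP}
|\Gamma^\mu|\leq C\ \text{ on }\{|\operatorname{Im}x|\leq1/\mu\},\qquad
\|\partial^\beta\Gamma_\lambda\|_{2}\leq C(2\lambda)^{|\beta|}\lambda^{-\sigma}
\end{equation}
for all multi-indices $\beta$.

For functions on a compact interval $I$ we set
\[
[a]_I=\sup_{J\subset I}\Big|\int_Ja\,dt\Big|,\qquad \|y\|_{BV}=\sup_I|y|+\int_I|y'|\,dt,
\]
where $J$ runs over subintervals and $y$ is absolutely continuous. The second norm is submultiplicative, and integration by parts gives
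\begin{equation}\label{eq:prod}
[ay]_I\leq[a]_I\,\|y\|_{BV}.
\end{equation}
For an entire function $f$ and a curve $\gamma$ we define
\[
Q_r(f;\gamma,I)=\sup\big\{[f(\gamma+y)]_I\;:\;y\colon I\to\C^n,\ \|y\|_{BV}\leq r\big\}.
\]
This quantity is subadditive under subdivision of $I$. It is monotone in $I$, because $y$ can be extended by constants. Taylor's formula and \eqref{eq:prod} show
\begin{equation}\label{eq:taylor}
Q_r(f;\gamma,I)\leq\sum_\beta\frac{r^{|\beta|}}{\beta!}\,[\partial^\beta f(\gamma)]_I .
\end{equation}
If $\|y_1\|_{BV},\|y_2\|_{BV}\leq r/2$, then Cauchy's estimate on the complex line through $y_1$ and $y_2$ gives
\begin{equation}\label{eq:cauchy}
[f(\gamma+y_1)-f(\gamma+y_2)]_I\leq\frac2r\,Q_r(f;\gamma,I)\,\|y_1-y_2\|_{BV}.
\end{equation}

\section{Tame curves}\label{sec:tame}

Fix $\mu$ and $I=[t_0,t_0+\ell]$. We call a curve $\gamma\colon I\to\R^n$ \emph{$(r,K)$-tame} if
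\[
[\Gamma^\mu(\gamma+y_1)-\Gamma^\mu(\gamma+y_2)]_I\leq K\|y_1-y_2\|_{BV}
\]
for all $y_i\colon I\to\C^n$ with $\|y_i\|_{BV}\leq r$. This property passes to subintervals. Every real curve at $BV$-distance at most $r/2$ from $\gamma$ is then $(r/2,K)$-tame. The \emph{defect} of $\gamma$ is $e=\gamma''+\Gamma^\mu(\gamma)(\gamma',\gamma')$.

For $z=(x,v)\in\C^{2n}$ let $x_z$ be the geodesic of $\Gamma^\mu$ with data $z$ at time $t_0$, and let $h_z(t)=x+(t-t_0)v$. We write $z_\gamma=(\gamma(t_0),\gamma'(t_0))$ and
\[
|z|_\ell=|x|+\ell|v|,\qquad\|y\|_\ell=\sup_I|y|+\ell\sup_I|y'|\geq\|y\|_{BV}.
\]

\begin{lem}\label{lem:tame}
For every $R$ there are $c>0$ and $R'$ with the following property. Let $\ell(1+K)\leq c$ and $r\leq\min\{\ell,1/\mu\}$. Let $\gamma$ be $R$-bounded and $(r,K)$-tame, with $\ell[e]_I\leq r/8$. Then for all $z,\tilde z$ in the complex ball $|z-z_\gamma|_\ell<r/4$, the curve $x_z$ exists on $I$, is $R'$-bounded, depends holomorphically on $z$, and
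\begin{align}
\|x_z-\gamma\|_\ell&\leq3|z-z_\gamma|_\ell+3\ell[e]_I,\label{eq:close}\\
\|x_z-x_{\tilde z}-h_{z-\tilde z}\|_\ell&\leq\tfrac1{10}|z-\tilde z|_\ell.\label{eq:affine}
\end{align}
\end{lem}

\begin{proof}
Write $N(x)=\Gamma^\mu(x)(x',x')$. If $\|x-\gamma\|_\ell\leq r$, then $|x'|\leq R+1$ and, by \eqref{eq:LP}, $|N(x)|\leq C_1$ for some $C_1\geq R$. Let $X$ be the set of $\cC^{1,1}$-curves $x\colon I\to\C^n$ with $\|x-\gamma\|_\ell\leq r$ and $|x''|\leq C_1$. It is complete with respect to $\|\cdot\|_\ell$. For $x\in X$ we have $\|x'\otimes x'\|_{BV}\leq C$. So tameness and \eqref{eq:prod} give
\begin{equation}\label{eq:N}
[N(x)-N(\tilde x)]_I\leq C(1+K)\|x-\tilde x\|_{BV}\qquad(x,\tilde x\in X).
\end{equation}

Let $P_zx$ be the curve with data $z$ and second derivative $-N(x)$. A curve $y$ with vanishing data satisfies $\|y\|_\ell\leq2\ell[y'']_I$. Hence $P_z$ is $\frac1{30}$-Lipschitz if $c$ is small. Moreover,
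\[
\|P_z\gamma-\gamma\|_\ell\leq2|z-z_\gamma|_\ell+2\ell[e]_I\leq\tfrac34r .
\]
Thus $P_z$ maps $X$ to itself, and its fixed point $x_z$ satisfies \eqref{eq:close}. The iterates $P_z^k\gamma$ are holomorphic in $z$ and converge uniformly. Finally, $P_z-P_{\tilde z}=h_{z-\tilde z}$. So the left side of \eqref{eq:affine} is at most $\frac1{30}\|x_z-x_{\tilde z}\|_\ell$, and $\|x_z-x_{\tilde z}\|_\ell\leq3|z-\tilde z|_\ell$.
\end{proof}

\section{Averaging along tame geodesics}\label{sec:av}

Given $\mu$ and $K$, let $Z(I,R,r)$ be the compact set of all $z\in\R^{2n}$ for which $x_z$ exists on $I$ and is $R$-bounded and $(r,K)$-tame. On this set, integration along the truncated flow gains almost half a derivative.

\begin{prop}\label{prop:av}
For $0<\eps<1$ and $R>0$ there are $c,C>0$ with the following property. Let $\lambda^{1-\eps}\leq\mu\leq2\lambda^{1-\eps}$, and let $I$ have length $\ell\geq1/\mu$ with $\ell(1+K)\leq c$. Then every $f\in L^2(\R^n)$ with spectrum in $\{\lambda/2\leq|\xi|\leq2\lambda\}$ satisfies
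\[
\int_{Z(I,R,\frac1{4\mu})}[f(x_z)]_I^2\,dz\leq C\,\ell\,\lambda^{2\eps-1}\|f\|_2^2 .
\]
\end{prop}

\begin{proof}
We may assume that $f$ is real valued and $\|f\|_2=1$. Set $\Lambda=\lceil\lambda^{\eps/2}\rceil$. The geodesic spray of $\Gamma^\mu$ has bounded divergence on bounded sets, uniformly in $\mu$. So its flow changes Lebesgue measure by a bounded factor along $R$-bounded geodesics.

\emph{Step 1: distant times are uncorrelated.} Let $r$ be a fixed multiple of $1/\mu$, with $r\leq1/\mu$, and let $Z=Z(I,R,r)$. Choose a maximal $\frac r{100}$-separated set $\{z_i\}\subset Z$ with respect to $|\cdot|_\ell$. It has at most $C\lambda^{2n}$ elements. Let $\chi_i\geq0$ be rescaled translates of a fixed bump function, equal to $1$ on the $\frac r{100}$-ball around $z_i$ and supported in the $\frac r{50}$-ball. Lemma \ref{lem:tame} applies to each $x_{z_i}$, with $e=0$. Hence $\chi=\sum\chi_i$ satisfies
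\begin{equation}\label{eq:chi}
1_Z\leq\chi\leq C\cdot1_{Z(I,R',r/2)} .
\end{equation}
We claim that for all $s,t\in I$ with $|t-s|\geq\ell/\Lambda$,
\begin{equation}\label{eq:decor}
\Big|\int\chi(z)f(x_z(s))f(x_z(t))\,dz\Big|\leq C\lambda^{-1}.
\end{equation}

Set $\tau=(t-s)/\ell$ and consider, on the $\frac r4$-ball around $z_i$, the map
\[
z\mapsto(a,b)=\Big(x_z(s),\ \frac{x_z(t)-x_z(s)}{\tau}\Big).
\]
We use $|\cdot|_\ell$ in the source and $|a|+|b|$ in the target. By \eqref{eq:affine}, this map differs by a $\frac1{10}$-Lipschitz map from the linear map $(x,v)\mapsto(x+(s-t_0)v,\ell v)$. The linear map and its inverse have norm at most $2$. So our map is uniformly bilipschitz. It is holomorphic, hence on the $\frac r8$-ball its derivatives of order $j$ with respect to $(x,\ell v)$ are at most $C_jr^{1-j}$. The same follows for its inverse. The contribution of $\chi_i$ to \eqref{eq:decor} is therefore
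\[
\ell^{-n}\iint\omega(a,b)f(a)f(a+\tau b)\,db\,da,
\]
where $\omega$ is smooth, supported in a ball of radius $Cr$, and $|\partial^\beta\omega|\leq C_\beta r^{-|\beta|}$.

For every $k\geq0$ we can write $f=\Delta^kf_k$ with $\|f_k\|_\infty\leq C_k\lambda^{n/2-2k}$. Integrating by parts in $b$, we bound the last expression by $C_k\lambda^n(\lambda r|\tau|)^{-2k}$. Since $\lambda r|\tau|\geq\lambda^{\eps/2}/C$, a large $k$ and summation over $i$ give \eqref{eq:decor}.

\emph{Step 2: iteration.} Put
\[
E(I,R,r)=\int_{Z(I,R,r)}\Big(\int_If(x_z)\,dt\Big)^2dz .
\]
If $\ell\geq\Lambda/\mu$, divide $I$ into $\Lambda$ equal intervals $I_j$. Replace $1_Z$ by $\chi$ and expand the square. Products of integrals over non-adjacent intervals are controlled by \eqref{eq:decor}. The remaining products add up to at most three times the sum of the squares. In each square we use \eqref{eq:chi} and pass to the data at the initial time of $I_j$. This yields
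\[
E(I,R,r)\leq C\sum_jE(I_j,R',r/2)+C\ell\lambda^{-1}.
\]
Starting with $r=\frac1{4\mu}$, we repeat this until the intervals are shorter than $\Lambda/\mu$. The number of steps is bounded in terms of $\eps$, so one choice of $c$ and $C$ serves for all of them. On a final interval $J$, the Cauchy--Schwarz inequality and the bound on the Jacobian of the flow give $E\leq C|J|^2$. Altogether,
\begin{equation}\label{eq:E}
E(I,R,\tfrac1{4\mu})\leq C\ell\Lambda/\mu\leq C\ell\lambda^{3\eps/2-1}.
\end{equation}

\emph{Step 3: subintervals.} The dyadic subintervals $J$ of $I$ of length at least $1/\mu$ form at most $C\log\lambda$ generations. Any subinterval of $I$ is a union of at most two of them from each generation and of at most two intervals shorter than $2/\mu$. Hence
\[
[f(x_z)]_I^2\leq C\log\lambda\sum_J\Big(\int_Jf(x_z)\,dt\Big)^2+\frac C\mu\int_If(x_z)^2\,dt .
\]
We integrate over $z$ and apply \eqref{eq:E} to each $J$. The resulting factor $\log^2\lambda$ is at most $C\lambda^{\eps/2}$.
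\end{proof}

Applying the proposition to all $\partial^\beta\Gamma_\lambda$ and using \eqref{eq:taylor}, we obtain under the same assumptions
\begin{equation}\label{eq:avQ}
\int_{Z(I,R,\frac1{4\mu})}Q_{4/\lambda}(\Gamma_\lambda;x_z,I)^2\,dz\leq C\ell\lambda^{2\eps-1}\|\Gamma_\lambda\|_2^2 .
\end{equation}

\section{Stable geodesics}\label{sec:stable}

We call a geodesic $\gamma\colon[0,T]\to\R^n$ \emph{$K$-stable} if $\Gamma^\mu(\gamma)\to\Gamma(\gamma)$ in $L^1(0,T)$ and
\[
Q_{1/\nu}(\Gamma_\nu;\gamma,[0,T])\leq K\nu^{-1-\kappa}\qquad\text{for all }\nu .
\]
It is \emph{stable} if this holds for some $K$. Restrictions of stable geodesics are stable. By \eqref{eq:cauchy} and \eqref{eq:prod}, an $R$-bounded $K$-stable geodesic satisfies, for every $\mu$,
\begin{equation}\label{eq:stabletame}
\gamma\text{ is }(\tfrac1{2\mu},CK)\text{-tame}\qquad\text{and}\qquad[e]\leq CK\mu^{-1-\kappa}.
\end{equation}

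\begin{lem}\label{lem:lip}
Given $K,R,T$ there is $L$ such that two $R$-bounded $K$-stable geodesics whose initial data have distance $\delta\leq1/L$ have $\cC^1$-distance at most $L\delta$. In particular, a stable geodesic is determined by its initial data.
\end{lem}

\begin{proof}
Divide $[0,T]$ into equal intervals which are short enough for Lemma \ref{lem:tame}, and apply \eqref{eq:close} on one after the other. By \eqref{eq:stabletame} we find $L_0$ such that the following holds for all large $\mu$ and either of the two geodesics $\gamma$. If $|z-z_\gamma|\leq1/(L_0\mu)$, then $x_z$ exists on $[0,T]$ and has $\cC^1$-distance at most $L_0(|z-z_\gamma|+\mu^{-1-\kappa})$ from $\gamma$.

Take for $z$ the data of one of the geodesics. Then their distance is at most $L_0(\delta+2\mu^{-1-\kappa})$ for every large $\mu$ with $L_0\mu\delta\leq1$. Choose the largest such $\mu$, or let $\mu\to\infty$ if $\delta=0$.
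\end{proof}

\begin{prop}\label{prop:stable}
Almost every curve of a regular family $\eta$ of $R$-bounded geodesics is stable.
\end{prop}

\begin{proof}
Regularity of $\eta$ gives
\begin{equation}\label{eq:L2}
\int\|f(\gamma)\|^2_{L^2(0,T)}\,d\eta\leq C\|f\|_2^2 .
\end{equation}
Since $\sum_\mu\|\Gamma-\Gamma^\mu\|_2<\infty$, the first condition in the definition of stability holds almost surely. We discard the curves for which it fails. For $0<\theta\leq1$ consider the following statement.

\smallskip
\noindent$(S_\theta)$\quad For almost every $\gamma$ there is $K$ such that $Q_{1/\lambda}(\Gamma_\lambda;\gamma,I)\leq K\lambda^{-1-2\kappa}$ for all $\lambda$ and all $I\subset[0,T]$ with $|I|\leq\lambda^{-\theta}$.
\smallskip

By \eqref{eq:LP}, only large $\lambda$ matter here. By subadditivity, the proposition follows once $(S_\theta)$ is known for some $\theta\leq\kappa$.

We begin with $(S_1)$. If $|I|\leq1/\lambda$, then \eqref{eq:taylor} gives
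\[
Q_{1/\lambda}(\Gamma_\lambda;\gamma,I)\leq\lambda^{-1/2}\sum_\beta\frac{\lambda^{-|\beta|}}{\beta!}\|\partial^\beta\Gamma_\lambda(\gamma)\|_{L^2(0,T)} .
\]
By \eqref{eq:LP} and \eqref{eq:L2}, the right side has norm at most $C\lambda^{-1-3\kappa}$ in $L^2(\eta)$. Multiplying by $\lambda^{1+2\kappa}$ and summing over $\lambda$ proves $(S_1)$.

It remains to show that $(S_\theta)$ implies $(S_{\theta-\kappa})$ if $\theta>\kappa$. Let $G_K$ be the set of curves which satisfy the estimate in $(S_\theta)$ with a given $K$. Let $\lambda$ be large in terms of $K$. Set $\eps=\kappa/2$ and $\ell=2\lambda^{\kappa-\theta}$, and choose $\mu$ as in Proposition \ref{prop:av}. Then $\ell\geq1/\mu$, and $\ell\to0$ as $\lambda\to\infty$.

Let $\gamma\in G_K$ and $|I|=\ell$. Subdividing $I$, we get
\[
Q_{1/\nu}(\Gamma_\nu;\gamma,I)\leq K(1+\ell\nu^\theta)\nu^{-1-2\kappa}\qquad\text{for all }\nu .
\]
For $\nu\leq\lambda$ the right side is at most $3K\nu^{-1-\kappa}$. Its sum over $\nu>\lambda$ is at most $CK\lambda^{-1-\kappa}$, because $\theta\leq1$. Therefore \eqref{eq:stabletame} holds on $I$ for our $\mu$.

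Let $z=z_\gamma$ be the data of $\gamma$ at the initial time of $I$. Since $(1-\eps)(1+\kappa)>1$, Lemma \ref{lem:tame} gives $\|x_z-\gamma\|_\ell\leq1/\lambda$. Hence $z\in Z(I,R',\frac1{4\mu})$, with tameness constant $CK$, and
\[
Q_{1/\lambda}(\Gamma_\lambda;\gamma,I)\leq Q_{4/\lambda}(\Gamma_\lambda;x_z,I).
\]
The distribution of $z_\gamma$ has bounded density. So \eqref{eq:avQ} yields
\[
\int_{G_K}Q_{1/\lambda}(\Gamma_\lambda;\gamma,I)^2\,d\eta\leq C\ell\lambda^{2\eps-1-2\sigma}=C\ell\lambda^{-2-5\kappa}.
\]
There are at most $C/\ell$ intervals $I\subset[0,T]$ of length $\ell$ such that every subinterval of $[0,T]$ of length at most $\lambda^{\kappa-\theta}$ lies in one of them. We sum over these, multiply by $\lambda^{2+4\kappa}$ and sum over $\lambda$. The result is finite. This proves the estimate in $(S_{\theta-\kappa})$ almost everywhere on $G_K$, and $K$ was arbitrary.
\end{proof}

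\section{The geodesic flow}\label{sec:flow}

The passage from uniqueness to existence and stability follows the scheme of \cite{Amb}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cover $M$ by countably many open sets $U_i$, each relatively compact in a chart. In each of these charts cut off $\Gamma$ outside $U_i$. Let $\eta$ be a regular family. Fix $i$, an integer $R$ and an interval with endpoints in $T\mathbb Q$. The restrictions to this interval which lie in $U_i$ and are $R$-bounded form a regular family in $\R^n$. By Proposition \ref{prop:stable}, for almost every curve all these countably many restrictions are stable.

If two such curves have the same velocity at a time $t<T$, then by Lemma \ref{lem:lip} they agree shortly after $t$. So they coincide if their initial velocities do. This is the first claim in (1). Applied to the sum of the families defined by two flows, it gives uniqueness. Sorting the curves according to a finite sequence of charts and intervals, the constants $K,R$ and the approximate initial velocity, we also obtain the Lipschitz property in (3) from Lemma \ref{lem:lip}.

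Let $g_k$ be as in (2), with Christoffel symbols $\Gamma^{(k)}$. Let $\eta_k$ be the image of $\m|_V$ under the map which assigns to $v$ its $g_k$-geodesic. These curves are uniformly $\cC^{1,1}$, so a subsequence of $\eta_k$ converges weakly to a measure $\eta$ on $\cC^1([0,T],M)$. The Liouville measure of $g_k$ is invariant, and its density converges locally uniformly to that of $\m$. Hence the distribution of $\gamma'(t)$ under $\eta$ is at most $\m$. For $t=0$ it is $\m|_V$.

To see that $\eta$ is concentrated on geodesics, fix $U_i$, an interval $[a,b]$ and a bounded continuous $\tilde\Gamma$. On the open set of curves mapping $[a,b]$ to $U_i$ consider the continuous function
\[
\Big|\gamma'(b)-\gamma'(a)+\int_a^b\tilde\Gamma(\gamma)(\gamma',\gamma')\,dt\Big| .
\]
Its $\eta_k$-integral is at most $C\|\tilde\Gamma-\Gamma^{(k)}\|_{L^1(U_i)}$. So its $\eta$-integral is at most $C\|\tilde\Gamma-\Gamma\|_{L^1(U_i)}$. Replacing $\tilde\Gamma$ by $\Gamma$ in the integrand causes an error of the same size. Letting $\tilde\Gamma\to\Gamma$ gives the claim.

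Thus $\eta$ is a regular family. By the first claim in (1) it is induced by a Borel map $v\mapsto\gamma_v$, which is a regular geodesic flow. By uniqueness the whole sequence $\eta_k$ converges. Weak convergence of the measures on the graphs of maps to the measure on the graph of a map is equivalent to convergence of the maps in measure. This proves (2). Mollification of $g$ near the base points of $V$ now gives the existence in (1).

It remains to prove invariance of $\m$. We know that $(\Phi_t)_*(\m|_V)\leq\m$, so $\Phi_t$ does not decrease the measure of any set. For small $\tau$ there is a backward flow $\Phi_{-\tau}$, with the same property, on a compact set containing all the velocities $\Phi_t(v)$. Applying (1) to the reversed curves gives $\Phi_{-\tau}\circ\Phi_t=\Phi_{t-\tau}$ almost everywhere. After finitely many such steps we see that $\Phi_t$ has, on a set of full measure, a left inverse which does not decrease measure either. This proves (3).
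\end{proof}

\section{Uniqueness among all geodesics}\label{sec:classical}

Let now $\Gamma\in\cC^{0,\alpha}(\R^n)$ have compact support, where $\frac{4n-1}{4n+1}<\alpha<1$. Then $\|\Gamma_\lambda\|_\infty+\|\Gamma_\lambda\|_2\leq C\lambda^{-\alpha}$, and the previous sections apply. On short intervals every curve is now tame. This allows us to control the high frequencies along \emph{all} geodesics near a typical one.

\begin{lem}\label{lem:all}
There is $\eps>0$ such that almost every curve $\gamma$ of a regular family $\eta$ of $R$-bounded geodesics has the following property, for some $K$. If $1/\delta$ is a power of two, $J\subset[0,T]$ is an interval and $\zeta$ is a geodesic with $|\zeta-\gamma|+|\zeta'-\gamma'|\leq\delta$ on $J$, then
\[
[(\Gamma-\Gamma^{1/\delta})(\zeta)]_J\leq K\delta^{1+\eps/2}.
\]
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. Let $\lambda>1/\delta$ and choose $\mu$ as in Proposition \ref{prop:av}. Divide $[0,T]$ into equal intervals $I$ whose length $\ell$ is comparable to $\lambda^{-(1-\alpha)/2-\eps}$. For small $\eps$ we have $\ell\geq1/\mu$. On the strip in \eqref{eq:LP}, $|\partial\Gamma^\mu|\leq C\mu^{1-\alpha}$. So every curve on $I$ is $(1/\mu,C\ell\mu^{1-\alpha})$-tame. Since $\ell^2\mu^{1-\alpha}\to0$, the smallness assumptions of Lemma \ref{lem:tame} and Proposition \ref{prop:av} hold.

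Let $I$ meet $J$. By Peano's theorem we can extend $\zeta$ as a geodesic to all of $I$. The difference $y=\zeta-\gamma$ satisfies $|y''|\leq C(|y|^\alpha+|y'|)$. Thus $\|y\|_\ell\leq C\delta+C\ell^2\|y\|_\ell^\alpha$. As $\ell^2\leq\delta^{1-\alpha}$, we get $\|y\|_\ell\leq C\delta$.

The defect of $\zeta$ satisfies $\ell[e]_I\leq C\ell^2\mu^{-\alpha}\leq C\lambda^{-1-\eps}$. By \eqref{eq:close}, every real $z$ with $|z-z_\zeta|_\ell\leq1/\lambda$ satisfies $\|x_z-\zeta\|_\ell\leq4/\lambda$. It lies in $Z=Z(I,R',\frac1{4\mu})$ for a suitable $R'$, and
\[
[\Gamma_\lambda(\zeta)]_I\leq q_I(z):=1_Z(z)\,Q_{4/\lambda}(\Gamma_\lambda;x_z,I).
\]
Let $\bar q_I(\gamma)^2$ be the mean of $q_I^2$ over the ball $|z-z_\gamma|_\ell\leq C\delta$, which contains all these $z$. Averaging over them and summing over $I$ gives
\[
[\Gamma_\lambda(\zeta)]_J\leq C(\lambda\delta)^n\sum_I\bar q_I(\gamma).
\]
The right side, with the sum taken over all $I$, does not depend on $\zeta$ or $J$. Regularity of $\eta$ gives $\|\bar q_I\|_{L^2(\eta)}\leq C\|q_I\|_2$. So, by \eqref{eq:avQ}, the right side has $L^2(\eta)$-norm at most
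\begin{equation}\label{eq:top}
C(\lambda\delta)^n\ell^{-1/2}\lambda^{\eps-1/2-\alpha}\leq C\lambda^{-\alpha}\cdot(\lambda\delta)^n\lambda^{-(1+\alpha)/4+3\eps/2}.
\end{equation}

We use this for $\lambda\leq\lambda_*:=\delta^{-(1+\eps)/\alpha}$. The total exponent of $\lambda$ is positive, so the sum of these bounds is comparable to the value at $\lambda_*$. The assumption on $\alpha$ says that $n(1-\alpha)<(1+\alpha)/4$. Hence, for small $\eps$, this value is at most $C\lambda_*^{-\alpha}=C\delta^{1+\eps}$. The frequencies $\lambda>\lambda_*$ contribute at most $C\delta^{1+\eps}$ by the uniform bound on $\Gamma_\lambda$. Multiplying by $\delta^{-1-\eps/2}$ and summing over $\delta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
Let $\gamma$ be a geodesic in a chart which is stable and has the property in Lemma \ref{lem:all}. Let $\zeta$ be a geodesic on a short interval $J$, with speed bounded independently of $J$. Assume that $\zeta$ and $\gamma|_J$ have the same data at one endpoint of $J$, or that they have the same two endpoints. We claim that $\zeta=\gamma|_J$.

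Set $y=\zeta-\gamma$ and $d=\sup_J|y'|$. The function $y'$ has a zero or has mean zero. Hence $d\leq[y'']_J\leq C|J|$. Also $\|y\|_{BV}\leq2|J|d$. If $d>0$, choose a power of two $\delta$ with $2d\leq\delta<4d$, and split $\Gamma$ at the frequency $\mu=1/\delta$. We estimate the low frequencies as in \eqref{eq:N}, using \eqref{eq:stabletame}. For the high frequencies we apply Lemma \ref{lem:all} to $\zeta$ and to $\gamma$. This gives
\[
d\leq[y'']_J\leq C_\gamma\big(|J|\,d+d^{1+\eps/2}\big),
\]
which is impossible for short $J$. The claim follows.

In particular, no geodesic branches off $\gamma$. Suppose that $g$ is Lorentzian and $\gamma$ is timelike. A point of $\gamma$ has a globally hyperbolic neighborhood in which the Euclidean length of a causal curve is comparable to the distance of its endpoints \cite[Section 2]{LLS}. There the endpoints of a short piece $\gamma|_J$ are joined by a maximal curve $\zeta$, see \cite{Sae}. By \cite[Theorem 1.1 and Lemma 3.1]{LLS}, $\zeta$ can be parametrized on $J$ as a geodesic, and its speed is then at most a constant times its Euclidean length divided by $|J|$. So the claim applies, and $\gamma|_J$ is maximal.

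Finally, let $V\subset TM$ be open and relatively compact. Theorem \ref{thm:main} gives a regular geodesic flow on $V\times[-T,T]$ for some $T>0$. Localizing as in Section \ref{sec:flow}, we see that for $v$ outside a null set $B$ the curve $\gamma_v$ has the above properties at all times in $(-T,T)$. The vectors whose iterates under $\Phi_{T/2}$ or $\Phi_{-T/2}$ meet $B$ before leaving $V$ form a null set. Exhausting $TM$ by countably many sets $V$ finishes the proof.
\end{proof}

\section{Lenses}\label{sec:lens}

We turn to the example. A rotationally symmetric lens with prescribed deflection is given by an Abel integral \cite{Lun}. This integral has order $\frac12$, which is how the critical exponent enters. Let $g_0$ be the Euclidean metric on $\R^2$.

\begin{lem}\label{lem:lens}
Let $\vartheta$ be a smooth odd function supported in $\{\frac13\leq|L|\leq\frac23\}$, with $|\vartheta^{(j)}|\leq A\Lambda^j$ for $j\leq2$. Assume that $\Lambda\geq1$ and that $A\Lambda^{1/2}$ is sufficiently small. Then there is a smooth function $w$, supported in the open unit disc, with
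\[
|w|\leq CA,\qquad|\nabla w|\leq CA\Lambda^{1/2},\qquad|\nabla^2w|\leq CA\Lambda^{3/2}
\]
and the following property. A geodesic of $e^{2w}g_0$ which enters the disc along an oriented line at signed distance $L$ from the center leaves it along that line rotated about the center by the angle $\vartheta(L)$.
\end{lem}

\begin{proof}
Set $F(s)=\vartheta(\sqrt s)/(2\pi\sqrt s)$ and
\[
U(t)=\int_0^\infty F(t+s)\,s^{-1/2}\,ds,\qquad u(r)=U(r^2).
\]
Then $U$ is smooth, $|U|\leq CA$, and $u$ vanishes for $r\geq\frac23$. Split the integral for $U^{(j)}$ at $s=1/\Lambda$ and integrate by parts in the second piece. This gives $|U^{(j)}|\leq CA\Lambda^{j-1/2}$ for $j=1,2$. So $D(x)=e^{-u(|x|)}x$ is a diffeomorphism which is $\cC^1$-close to the identity. The function $w$ defined by $w(D(x))=u(|x|)$ satisfies the stated bounds. In polar coordinates,
\[
D^*(e^{2w}g_0)=(1-ru'(r))^2dr^2+r^2d\varphi^2 .
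\]
By Clairaut's relation, a geodesic with $0<L<1$ turns at $r=L$ and satisfies $|d\varphi/dr|=L(1-ru')/(r\sqrt{r^2-L^2})$. The angle it sweeps exceeds the Euclidean one by
\[
-2L\int_L^\infty\frac{u'(r)\,dr}{\sqrt{r^2-L^2}}
=-2L\int_0^\infty\!\!\int_0^\infty\frac{F'(L^2+s+t)}{\sqrt{st}}\,ds\,dt=2\pi LF(L^2).
\]
This equals $\vartheta(L)$. The case $L<0$ follows by reflection, and radial lines are geodesics.
\end{proof}

\section{Final arguments}\label{sec:example}

\subsection{The metric}
For $k\geq k_0$, with $k_0$ large, set
\[
\rho_k=\frac1{10k^2},\qquad n_k=\lceil e^{\sqrt k}\rceil,\qquad A_k=\frac{k^3}{n_k}.
\]
\emph{Row $k$} consists of the discs of radius $\rho_k$ with centers $(o_k+ik^{-2},1/k)$, where $i\in\mathbb Z$, $|i|\leq4k^2$. The offset $o_k$ is uniformly distributed in $[0,k^{-2}]$. All these discs are disjoint.

Divide $(\frac13,\frac23)$ into $n_k$ equal intervals. A disc and one of these intervals define a \emph{channel}: the set of lines whose distance from the center, divided by $\rho_k$, lies in the interval. The two end pieces of the interval of relative length $k^{-2}$ define the \emph{margin} of the channel. To each channel we attach a variable $\xi$, uniformly distributed in $[-1,1]$. All offsets and all these variables are independent.

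In each disc we place a lens from Lemma \ref{lem:lens}, rescaled by $\rho_k$. On each of the $n_k$ intervals, its function $\vartheta$ is $A_k\xi$ times a bump function which is supported in the interval and equals $1$ off the end pieces. We can take $\Lambda=Ck^2n_k$. The sum $w_k$ of the conformal exponents in row $k$ then satisfies
\[
\|w_k\|_{\cC^1}\leq Ck^6n_k^{-1/2},\qquad\|w_k\|_{\cC^2}\leq Ck^{10}n_k^{1/2}.
\]
By interpolation, $w=\sum w_k$ converges in $\cC^{1,\alpha}$ for every $\alpha<\frac12$. The metric $g=e^{2w}g_0$ is smooth above the horizontal axis. It is Euclidean below the axis and outside a compact set. We will show that it almost surely satisfies Theorem \ref{thm:example}.

We describe a line oriented upwards by $p=(a,\sin\varphi)$, where $a$ is its intersection with the horizontal axis and $\varphi$ its angle with the vertical. Lebesgue measure in these coordinates equals $dL\,d\varphi$, where $L$ is the signed distance from any fixed point. Let
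\[
\mathcal B=[-1,1]\times[-\tfrac14,\tfrac14],\qquad\mathcal B'=[-2,2]\times[-\tfrac13,\tfrac13].
\]
A line near $\mathcal B'$ meets at most one disc of a row. Thus row $k$ acts on such lines by a measure preserving diffeomorphism $S_k$ with $|S_k-\mathrm{id}|\leq CA_k$. For large $k_0$, all compositions below move points by less than $\frac1{100}$, so we need not specify their domains.

Since $\nabla w$ is small, a geodesic crossing the axis with tangent line in $\mathcal B$ keeps moving upwards. If $p_k$ is the line along which it approaches row $k$, then $p_{k-1}=S_k(p_k)$. Let $q=p_{k_0-1}$ be its final line. Then
\[
p_k=\Psi_k(q),\qquad\Psi_k:=S_k^{-1}\circ\dots\circ S_{k_0}^{-1}.
\]
The maps $\Psi_k$ converge uniformly to a continuous map $\Psi$, and $\Psi^{-1}(E)$ has the same measure as $E$ for every Borel set $E\subset\mathcal B$. Followed backwards, a geodesic with final line $q$ is unique, and it crosses the axis along $\Psi(q)$.

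\subsection{Separation of nearby lines}
Divide $\mathcal B'$ into $N^2$ congruent rectangles, each side into $N$ parts. Choose one rectangle at random and two independent uniformly distributed lines $p_N,p_N'$ in it. Call the distribution of this pair $\pi_N$. We send both lines through the rows $N,N-1,\dots$ and obtain lines $p_k,p_k'$. Let $Y_{m,N}$ be the $\pi_N$-probability that the angles of $p_m$ and $p_m'$ differ by at most $1/n_m$. It is a function of the random metric.

\begin{lem}\label{lem:sep}
For $m\geq k_0$ and $N\geq2m$, the expectation of $Y_{m,N}$ is at most $C/m$.
\end{lem}

\begin{proof}
Probabilities refer to the metric and the pair together. We say that row $k$ \emph{fails} if one of $p_k,p_k'$ lies in a margin of this row, or if both lie in the same channel. It \emph{kicks} if it does not fail and at least one of the two lines lies in one of its channels. A row which neither fails nor kicks leaves both lines unchanged.

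Given the pair and the rows passed before, the signed distances of $p_k$ from the centers of row $k$ form an arithmetic progression with step $k^{-2}\cos\varphi$ and uniformly distributed offset. So $p_k$ lies in a channel with conditional probability at least $\frac1{15}$, and in a margin with conditional probability at most $Ck^{-2}$. The same holds for $p'_k$.

Let $k<j\leq\min\{N,k+\sqrt k\}$. We claim that each of the following events has probability at most $Ck^{-3}$:
\begin{enumerate}
\item[(a)] row $j$ kicks, and the angles of $p_{j-1},p_{j-1}'$ differ by at most $1/n_k$;
\item[(b)] row $j$ kicks, and $p_{j-1},p_{j-1}'$ lie in the same channel of row $k$.
\end{enumerate}
Condition on the initial pair, the rows before $j$ and all offsets. If row $j$ kicks, one of the lines is rotated about a center $c'$ by $\pm A_j\xi$, where $\xi$ does not affect the other line. Condition also on the remaining variables of row $j$. Since $A_j\geq k^3/(Cn_k)$, it suffices to show that the angle of rotation is confined to a set of measure at most $C/n_k$.

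This is clear for (a). In (b), the other line determines the channel and its center $c$. The signed distance $L$ of the rotated line from $c$ must lie in one of two intervals of length at most $\rho_k/n_k$. As a function of the angle, $L$ is a sinusoid plus a constant. Its derivative is, up to sign, the component of $c-c'$ along the line. If the line meets both discs, the normal component of $c-c'$ is at most $k^{-2}/5$, while $|c-c'|\geq k^{-2}/2$. So the derivative has absolute value at least $k^{-2}/4$. This proves the claim.

Next we bound the probability that $k$ is the first row to fail. Margins contribute $Ck^{-2}$. Otherwise $p_k,p_k'$ lie in the same channel, and there are three cases.

If the most recent kick occurred in a row $j\leq k+\sqrt k$, then (b) holds for this $j$. The total probability of this is at most $Ck^{-5/2}$.

If there was no such kick and $k+\sqrt k\leq N$, then the first line has missed all channels in $\lfloor\sqrt k\rfloor$ consecutive rows. This has probability at most $(14/15)^{\lfloor\sqrt k\rfloor}$.

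If there was no such kick and $k+\sqrt k>N$, then $p_k,p_k'$ are the initial lines. Given $p_N$ and $o_k$, the line $p_N'$ lies in the channel of $p_N$ with probability at most $CN\rho_k/n_k$, and $N\leq2k$.

In total we get $Ck^{-2}$. So some row $k>m$ fails with probability at most $C/m$. Suppose that none does. Up to probability $(14/15)^{\lfloor\sqrt m\rfloor}$, the last kick before row $m$ occurs in a row $j\leq m+\sqrt m$. By (a), the event defining $Y_{m,N}$ then contributes at most $Cm^{-5/2}$.
\end{proof}

By Fatou's lemma, almost surely
\begin{equation}\label{eq:fatou}
\inf_m\ \liminf_{N\to\infty}Y_{m,N}=0 .
\end{equation}
We fix a metric with this property.

\begin{lem}\label{lem:noninj}
The map $\Psi$ is not injective on any measurable set $E\subset\Psi^{-1}(\mathcal B)$ of positive measure.
\end{lem}

\begin{proof}
Assume the contrary. We may take $E$ compact, so that $\Psi|_E$ has a uniformly continuous inverse. The set $E_N=\Psi_N(E)\subset\mathcal B'$ has the same measure $|E|$ as $E$. By the Cauchy--Schwarz inequality,
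\[
\pi_N(E_N\times E_N)\geq(|E|/|\mathcal B'|)^2 .
\]
Let $q,q'\in E$ be such that $\Psi_N(q)$ and $\Psi_N(q')$ lie in the same rectangle. Then $|\Psi(q)-\Psi(q')|\leq C/N+2\sup|\Psi-\Psi_N|$. So $|q-q'|$ is uniformly small for large $N$. For fixed $m$, the same follows for the distance of $p_m=\Psi_m(q)$ and $p_m'=\Psi_m(q')$. Hence $\liminf_NY_{m,N}\geq(|E|/|\mathcal B'|)^2$ for every $m$, contradicting \eqref{eq:fatou}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $V$ consist of the upward vectors with length in $(1,2)$, with base point at height in $(-\frac14,0)$, and whose line lies in the interior of $\mathcal B$. At time $1$ every geodesic starting in $V$ is above all rows. The geodesics starting with a given $v\in V$ correspond bijectively to the points of the fiber of $\Psi$ over the line of $v$.

The set of lines with uncountable fiber is analytic, hence measurable. If (1) fails, there is a compact set $E\subset\mathcal B$ of positive measure over which all fibers are countable. By the Lusin--Novikov theorem, $\Psi^{-1}(E)$ is a countable union of Borel sets on which $\Psi$ is injective. One of them has positive measure, contradicting Lemma \ref{lem:noninj}.

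Assume that there is a regular geodesic flow on $V\times[0,T]$, where $0<T\leq1$. The vectors whose geodesics cross the axis before time $T/2$ form a set $V_1$ of positive measure. From then on these geodesics run in the smooth part of the metric. So the flow extends to a regular geodesic flow on $V_1\times[0,1]$. By Lusin's theorem we may assume that $V_1$ is compact and that $\Phi_1$ is continuous on it. By regularity, the compact set $W=\Phi_1(V_1)$ has positive measure.

Describe a vector in $W$ by its line $q$, its length $c$ and the time $\tau$ which its backward geodesic needs to reach the axis. For fixed $q$ and $c$, the time $\tau$ is a non-constant affine function of the position on the line. So $W$ has positive measure in the coordinates $(q,c,\tau)$ as well. If the vector is $\Phi_1(v)$, then $v$ is determined by $(\Psi(q),c,\tau)$. Therefore $(q,c,\tau)\mapsto(\Psi(q),c,\tau)$ is injective on $W$. By Fubini's theorem, some slice of $W$ with fixed $(c,\tau)$ contradicts Lemma \ref{lem:noninj}. This proves (2).

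For a product with a flat factor the argument is the same. One adds the position and the velocity in that factor to the parameters $(c,\tau)$.
\end{proof}

\begin{thebibliography}{CGHKS25}

\bibitem[Aiz78]{Aiz} M.~Aizenman, \emph{On vector fields as generators of flows: a counterexample to Nelson's conjecture}, Ann. of Math. 107 (1978), 287--296.

\bibitem[Amb04]{Amb} L.~Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. 158 (2004), 227--260.

\bibitem[BGK98]{BGK} D.~Bernard, K.~Gaw\c{e}dzki and A.~Kupiainen, \emph{Slow modes in passive advection}, J. Stat. Phys. 90 (1998), 519--569.

\bibitem[BS26]{BS} M.~Braun and M.~S\'alamo Candal, \emph{Comparison theory for Lipschitz spacetimes}, arXiv:2603.24195.

\bibitem[CGHKS25]{CGHKS} M.~Calisti, M.~Graf, E.~Hafemann, M.~Kunzinger and R.~Steinbauer, \emph{Hawking's singularity theorem for Lipschitz Lorentzian metrics}, arXiv:2501.18450.

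\bibitem[CC21]{CC} L.~Caravenna and G.~Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021), 1488--1520.

\bibitem[CJ10]{CJ} N.~Champagnat and P.-E.~Jabin, \emph{Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms}, Comm. Partial Differential Equations 35 (2010), 786--816.

\bibitem[CDL08]{CDL} G.~Crippa and C.~De~Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem[Dep03]{Dep} N.~Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris 337 (2003), 249--252.

\bibitem[DL89]{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

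\bibitem[GLPS88]{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

\bibitem[Gra20]{Graf} M.~Graf, \emph{Singularity theorems for $C^1$-Lorentzian metrics}, Comm. Math. Phys. 378 (2020), 1417--1450.

\bibitem[Har50]{Har} P.~Hartman, \emph{On the local uniqueness of geodesics}, Amer. J. Math. 72 (1950), 723--730.

\bibitem[HW51]{HW} P.~Hartman and A.~Wintner, \emph{On the problems of geodesics in the small}, Amer. J. Math. 73 (1951), 132--148.

\bibitem[JM15]{JM} P.-E.~Jabin and N.~Masmoudi, \emph{DiPerna--Lions flow for relativistic particles in an electromagnetic field}, Arch. Ration. Mech. Anal. 217 (2015), 1029--1067.

\bibitem[KLP21]{KLP} V.~Kapovitch, A.~Lytchak and A.~Petrunin, \emph{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021), 29--62.

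\bibitem[KOSS22]{KOSS} M.~Kunzinger, A.~Ohanyan, B.~Schinnerl and R.~Steinbauer, \emph{The Hawking--Penrose singularity theorem for $C^1$-Lorentzian metrics}, Comm. Math. Phys. 391 (2022), 1143--1179.

\bibitem[LLS21]{LLS} C.~Lange, A.~Lytchak and C.~S\"amann, \emph{Lorentz meets Lipschitz}, Adv. Theor. Math. Phys. 25 (2021), 2141--2170.

\bibitem[Lun64]{Lun} R.~K.~Luneburg, \emph{Mathematical theory of optics}, University of California Press, 1964.

\bibitem[S\"am16]{Sae} C.~S\"amann, \emph{Global hyperbolicity for spacetimes with continuous metrics}, Ann. Henri Poincar\'e 17 (2016), 1429--1455.

\bibitem[SS18]{SS} C.~S\"amann and R.~Steinbauer, \emph{On geodesics in low regularity}, J. Phys. Conf. Ser. 968 (2018), 012010.

\bibitem[Smi98]{Smith} H.~F.~Smith, \emph{A parametrix construction for wave equations with $C^{1,1}$ coefficients}, Ann. Inst. Fourier 48 (1998), 797--835.

\end{thebibliography}

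\end{document}
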